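\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}\ \ignorespaces}

\begin{document}

\title[Combinatorial correction terms]{Branched double covers of knots have\\ combinatorial correction terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Odd Khovanov homology approximates the Floer homology of the branched double cover of a knot, but it has not produced a counterpart of the correction terms. We construct such a counterpart. The Goeritz form of an arbitrary knot diagram is interpolated by a piecewise linear function, and we take the minimax value of this function in ordinary homology or in a Morava $K$-theory. The resulting numbers satisfy the Ozsv\'ath--Szab\'o inequality for every knot cobordism, orientable or not, whose double cover is negative definite. The proof is elementary and rests on duality between a knot and its mirror image. We obtain one concordance homomorphism for each prime and each chromatic height, and prove that they are linearly independent. An equivariant version bounds the slice genus. Donaldson's diagonalization theorem for branched double covers of $S^4$ and the Milnor conjecture follow without gauge theory or holomorphic curves.
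\end{abstract}

\maketitle

\section{Introduction}

Khovanov's categorification of the Jones polynomial \cite{Kh} became a tool of four-dimensional topology when Rasmussen \cite{Ras} extracted a concordance homomorphism from Lee's deformation \cite{Lee}. Many obstructions to sliceness have a different source. One passes to the branched double cover $\Sigma(K)$ and applies Donaldson's diagonalization theorem \cite{Don}, or its refinement by the \emph{correction terms} of Ozsv\'ath and Szab\'o \cite{OS03}. This is how Manolescu and Owens \cite{MO} define their homomorphism $\delta$. It is also how Lisca \cite{Lis} proved the slice--ribbon conjecture for two-bridge knots, on which Rasmussen's invariant sees only the signature. As far as we know, every proof of these obstructions uses gauge theory or holomorphic curves.

The natural place to look for a combinatorial replacement has been \emph{odd Khovanov homology}, which was designed in \cite{ORS} to approximate the Floer homology of $\Sigma(K)$. Much of its formal structure is now in place. Lubawski and Putyra \cite{LP} proved that mirror links have dual homology, Migdail and Wehrli \cite{MW} established functoriality up to sign, and spectral sequences to Floer homology were built in \cite{Sca,QY}. It has no evident Lee deformation, however. The closest substitute is Daemi's plane Floer homology \cite{Dae}, which is defined by abelian gauge theory. Daemi announced concordance homomorphisms derived from it, and it was used in \cite{SVZ} to compute the odd invariant of $2$-knots. Other concordance invariants come from coupling the odd complex with the deformed even one \cite{DLS,Lip}. None of these is known to recover Donaldson's obstruction.

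In this paper we construct combinatorial correction terms. We do not use the odd complex. We work directly with the Goeritz form $Q=\sum_e\eta_eu_e^2$ of a diagram, which may be indefinite. Let $T$ be the piecewise linear function that agrees with $t^2/2$ on the integers. For a characteristic covector $\chi$ representing a spin$^c$ structure $\fs$ on $\Sigma(K)$, put
\[
F_\chi(x)=\sum_e\eta_e\,T(u_e(x))-\frac{\chi(x)}2+\frac{\chi^2-\sigma(Q)}8 .
\]
This function has a minimax value in every theory $E$ that is either ordinary homology over a prime field or a Morava $K$-theory. We write $d_E(K,\fs)$ for twice this value. Our main result, Theorem~\ref{thm:definite}, is that
\[
d_E(K_1,\ft|_{\Sigma(K_1)})-d_E(K_0,\ft|_{\Sigma(K_0)})\ \ge\ \frac{c_1(\ft)^2+b_2(W)}4
\]
whenever the branched double cover $W$ of a connected cobordism from $K_0$ to $K_1$ is negative definite and $\ft$ is a spin$^c$ structure on $W$. It is remarked in \cite{LP} that duality for mirror links would follow from an extension to cobordisms. Our proof runs in the other direction. A band move restricts $F_\chi$ to a hyperplane, which gives one inequality at once, and mirror duality supplies the opposite one.

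At the spin structure we obtain surjective homomorphisms $\delta_E$ from the smooth concordance group to $\Z$. They all agree with the Manolescu--Owens invariant on alternating knots. Nevertheless they are linearly independent (Theorem~\ref{thm:indep}), because any even function that is a quadratic form outside a compact set can be approximated, after rescaling, by means of knot diagrams. The symmetry $x\mapsto-x$ gives further concordance invariants, which bound the slice genus (Theorem~\ref{thm:genus}). Two known theorems receive elementary proofs as a by-product: Donaldson's theorem for double covers of $S^4$ branched along connected surfaces, and the Milnor conjecture \cite{KM}. We do not know whether $d_{H\F_2}$ always equals the Ozsv\'ath--Szab\'o correction term, and the method says nothing about $4$-manifolds that are not branched double covers.

Several ingredients come from elsewhere. The values of $F_\chi$ at lattice points are the weights of N\'emethi's lattice cohomology \cite{Nem}, where sublevel sets are studied for definite plumbings. Minimax values, with their duality and additivity, belong to Viterbo's theory of generating functions \cite{Vit}. Their dependence on the coefficient field was observed by Laudenbach, see \cite{Wei}. The equivariant invariants are modeled on those of Baraglia and Hekmati \cite{BH}, and diagonalization is deduced from the inequality above as in \cite{OS03}.

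\subsection*{Organization of the paper}
Section~\ref{sec:basic} recalls Goeritz lattices and proves what we need about minimax values. The invariants are defined in Section~\ref{sec:new} and checked against Reidemeister moves in Section~\ref{sec:inv}. The main results are in Section~\ref{sec:app}: the inequality for definite cobordisms, the genus bound, and linear independence.

\section{Basic definitions}\label{sec:basic}

\subsection{Goeritz lattices}
Let $D\subset\R^2$ be a diagram of a link $L$. Color its regions as a checkerboard, with the unbounded region black. The \emph{Tait graph} of $D$ has a vertex for each black region and an edge for each crossing. Put $\eta_e=+1$ if the type $0$ resolution of $e$ keeps the two black corners apart, and $\eta_e=-1$ if it joins them. (The type $0$ resolution of a positive crossing is the oriented one.) Every connected signed graph in $S^2$, with one vertex chosen as the unbounded region, is the Tait graph of a connected diagram.

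Let $N=N(D)$ be the group of integer functions on the vertices that vanish on the unbounded region. Direct the edges arbitrarily and put $u_e(x)=x(\text{head of }e)-x(\text{tail of }e)$. The \emph{Goeritz form} is
\[
Q(x,x')=\sum_e\eta_e\,u_e(x)\,u_e(x').
\]
We write $\sigma(Q)$ for its signature and $Qx$ for the covector $Q(x,\cdot)$. A covector $\chi\in N^*$ is \emph{characteristic} if $\chi(x)\equiv Q(x,x)\pmod 2$ for all $x\in N$. We call it \emph{admissible} if in addition $\chi=Q\xi$ for some $\xi\in N\otimes\Q$, and then we put $\chi^2=Q(\xi,\xi)$. The following facts are classical, see \cite{GL} and \cite[Chapter~9]{Lic}.

\begin{enumerate}
\item[(G1)] Suppose $D$ is connected. Let $X_D$ be the double cover of $B^4$ branched along the pushed-in white surface. It is simply connected, its boundary is $\Sigma(L)$, and its intersection lattice is $(N,Q)$. Here $H_2(X_D)$ is identified with the first homology of the white surface, and the latter with $N$ by winding numbers. Thus spin$^c$ structures on $X_D$ correspond to characteristic covectors, and every spin$^c$ structure on $\Sigma(L)$ extends to $X_D$.
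\item[(G2)] Send the covector $x\mapsto x(v)$ to the lift of a vertical line through the region $v$, closed up at infinity. This defines a homomorphism $N^*/QN\to H_1(\Sigma(L))$, written $\chi\mapsto[\chi]$. For connected $D$ it is an isomorphism, and $[\chi]$ is Poincar\'e dual to the restriction of $\chi\in H^2(X_D)$. The choice of a lift of infinity affects only a global sign, which will not matter.
\item[(G3)] Suppose $L$ is oriented, and let $w(v)$ be half the winding number of $D$ around $v$. Let $\mathcal E_1$ be the set of edges at which the oriented resolution joins the black corners, and $\mathcal E_0$ the set of the other edges. Then $u_e(w)=0$ on $\mathcal E_1$ and $u_e(w)=\pm1$ on $\mathcal E_0$. Every vertex has even degree in $\mathcal E_1$, so $Qw$ is characteristic. For a knot $K$ one has $\sigma(K)=\sigma(Q)-Q(w,w)$.
\end{enumerate}

For a knot the group $H_1(\Sigma(K))$ has odd order. Hence a spin$^c$ structure $\fs$ is determined by $c_1(\fs)$, and the characteristic covectors with $[\chi]$ dual to $c_1(\fs)$ form one coset of $2QN$. We say that they \emph{represent} $\fs$. The spin structure $\fs_0$ is represented by $Qw$.

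\subsection{Minimax values}
Throughout, $E$ is one of the theories $H\Q$, $H\F_p$, or the Morava $K$-theory $K(n)$ at a prime $p$, with $n\ge1$. Each is a ring spectrum whose coefficients form a graded field, so that $E$-cohomology is dual to $E$-homology.

\begin{definition}
A function $F$ on a finite-dimensional real vector space $Z$ is \emph{quadratic at infinity} if $F=q+g$, where $q$ is a polynomial of degree at most two that has a critical point, and $g$ is bounded and Lipschitz. Its \emph{index} $k$ is the number of negative squares in the quadratic part of $q$. We call $F$ \emph{nondegenerate} if this quadratic part is nondegenerate.
\end{definition}

We treat two situations at once. In the \emph{plain} case, $m=0$ and $h_*=E_*$. In the \emph{symmetric} case, $F(-z)=F(z)$, the integer $m\ge0$ is arbitrary, and
\[
h_*(X,X')=H_*\big((X\times S^m)/{\pm1},\,(X'\times S^m)/{\pm1};\,\F_2\big)
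\]
for symmetric subsets $X'\subset X$ of $Z$. An equivariant map that is a weak equivalence induces an isomorphism on $h_*$.

Write $F^t=\{F<t\}$ for $t\le\infty$. Choose affine coordinates $z=(z_-,z_+,z_0)$, linear in the symmetric case, in which $q=|z_+|^2-|z_-|^2+\mathrm{const}$. Let $R$ exceed the Lipschitz constant of $g$. Then
\begin{equation}\label{eq:push}
\parbox{0.8\textwidth}{$F$ decreases when $z_-$ moves radially outwards in the range $|z_-|\ge R$, and when $z_+$ moves radially inwards in the range $|z_+|\ge R$.}
\end{equation}
Put $A=\{|z_-|\ge R\}$. Pushing $z_-$ outwards shows that $F^t\cap A\to A$ is a weak equivalence for every $t$. For $s\ll0$ we have $F^s\subset A$, and therefore
\begin{equation}\label{eq:rel}
h_*(F^t,F^s)\cong h_*(F^t,F^t\cap A).
\end{equation}
For $t=\infty$ the Thom isomorphism identifies this group with the homology of $\RP^m$, shifted by $k$. It is thus free on classes $e_0,\dots,e_m$, where $e_i$ has degree $k+i$ and corresponds to $\RP^i$.

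\begin{definition}
The \emph{minimax values} of $F$ are the numbers
\[
c_i^m(F)=\inf\big\{t: e_i\text{ lies in the image of }h_*(F^t,F^s)\to h_*(Z,F^s)\text{ for }s\ll0\big\},
\]
where $0\le i\le m$. In the plain case there is only one, denoted by $c_E(F)$.
\end{definition}

All minimax values of $q$ equal its critical value, and changing $F$ by at most $\varepsilon$ changes them by at most $\varepsilon$. In particular they are finite. If $F\ge t$ on $\{z_-=0\}$, then they are at least $t$. In the plain case, $e_0$ comes from $F^t$ exactly when a large sphere in a maximal negative subspace vanishes in the reduced group $\widetilde E_{k-1}(F^t)$. So $c_E(F)$ is the infimum of $F$ when $k=0$, and the height of a mountain pass when $k=1$.

\begin{lemma}[Restriction]\label{lem:restr}
Let $Y\subset Z$ be a linear subspace such that $F|_Y$ is quadratic at infinity, of index $k-j$. Then $c_i^m(F)\le c^m_{i+j}(F|_Y)$ whenever $i+j\le m$.
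\end{lemma}
\begin{proof}
Extend a maximal negative subspace $Y_-$ of $Y$ to a maximal negative subspace $Z_-$ of $Z$. Under the Thom isomorphisms, the inclusion of $Y$ induces the cap product with the Euler class of the bundle over $\RP^m$ with fiber $Z_-/Y_-$. This bundle is a sum of $j$ tautological line bundles, so $e_{i+j}$ is sent to $e_i$. It remains to note that $(F|_Y)^t\subset F^t$.
\end{proof}

\begin{lemma}[Duality]\label{lem:dual}
If $F$ is nondegenerate, then $c^m_{m-i}(-F)=-c_i^m(F)$.
\end{lemma}
\begin{proof}
Smoothing $g$ by convolution changes $F$ arbitrarily little, so we may assume that $F$ is smooth. Let $B=\{|z_-|\le R,\ |z_+|\le R\}$ and $\partial_\pm B=B\cap\{|z_\pm|=R\}$. Let $t$ be a regular value of $F$ on all faces of $B$, and put $B_-=B\cap\{F\le t\}$ and $B_+=B\cap\{F\ge t\}$.

By \eqref{eq:push}, \eqref{eq:rel} and excision, $e_i$ comes from $F^t$ if and only if it lies in the image of $h_*(B_-,B_-\cap\partial_-B)\to h_*(B,\partial_-B)$. Equivalently, it is killed by
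\[
h_*(B,\partial_-B)\longrightarrow h_*(B,B_-\cup\partial_-B).
\]
Lefschetz duality turns this map into the restriction $h^*(B,\partial_+B)\to h^*(B_+,B_+\cap\partial_+B)$. It turns $e_i$ into the class dual to the generator $e_{m-i}$ for $-F$. Since cohomology is dual to homology, this class restricts to zero if and only if $e_{m-i}$ does not come from $(-F)^{-t}$. Thus, for a dense set of $t$, exactly one of the two classes is reached. This is the claim.
\end{proof}

\begin{lemma}\label{lem:sum}
Consider nondegenerate functions in the plain case.
\begin{enumerate}
\item[(a)] If $F(z_1,z_2)=F_1(z_1)+F_2(z_2)$, then $c_E(F)=c_E(F_1)+c_E(F_2)$.
\item[(b)] Let $F_l=q_l+g_l$ and $F=q+g$, where the $q_l$ are quadratic forms converging to $q$, and the $g_l$ are uniformly bounded and converge to $g$ uniformly on compact sets. Then $c_E(F_l)\to c_E(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
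By Lemma~\ref{lem:dual} it suffices to prove the upper bounds $c_E(F)\le c_E(F_1)+c_E(F_2)$ and $\limsup c_E(F_l)\le c_E(F)$, and to apply them to the negated functions as well.

(a) Take $t_j>c_E(F_j)$ and classes in $E_*(F_j^{t_j},F_j^s)$ that map to $e_0$. Their cross product gives a class of the pair $(F^{t_1+t_2},F^{s+\max t_j})$. It maps to $e_0$, as one sees by projecting to the negative subspaces.

(b) Take $t>c_E(F)$ and a maximal negative subspace $Z_-$ for $q$. For large $l$ it is also maximal negative for $q_l$, and there is a sphere $S\subset Z_-$, independent of $l$, such that $F<t$ and $F_l<t$ on $S$ and on the part of $Z_-$ outside it. The class of $S$ vanishes in some compact subset of $F^t$. For large $l$ this subset lies in $F_l^t$, whence $c_E(F_l)\le t$.
\end{proof}

\subsection{Eliminating a variable}

\begin{lemma}\label{lem:elim}
Let $F$ and $F'$ be quadratic at infinity, with $F$ defined on $Z\times\R$. Suppose that one of the following holds.
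\begin{enumerate}
\item[(a)] Each function $F(z,\cdot)$ tends to $+\infty$ at both ends and has intervals as sublevel sets, and $F'(z)=\min_yF(z,y)$.
\item[(b)] The functions $-F$ and $-F'$ are as in \textup{(a)}.
\item[(c)] There is an affine hyperplane $H\subset Z$ such that $F(z,\cdot)$ is constant for $z\in H$, and is monotone and onto $\R$ for $z\notin H$. The function $F'$ is the one induced on $H$.
\item[(d)] $F(z,y)=F'(z)$.
\end{enumerate}
Then $F$ and $F'$ have the same minimax values, and so do $-F$ and $-F'$.
\end{lemma}
\begin{proof}
The list of cases is preserved by negation. So it is enough to fix $s\ll0$ and to give isomorphisms between $h_*(F^t,F^s)$ and $h_*(F'^t,F'^s)$ for $s<t\le\infty$ that have a fixed degree and are natural in $t$. We use repeatedly that an open subset of $Z\times\R$ whose nonempty fibers are intervals is homotopy equivalent to its image in $Z$. Indeed, a partition of unity provides a section. This settles (a) and (d).

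In case (c), the parts of $F^t$ and $F^s$ lying over $Z\setminus H$ are both equivalent to $Z\setminus H$. Hence the Gysin map of the hyperplane $H\times\R$ is an isomorphism from $h_*(F^t,F^s)$ to $h_{*-1}(F'^t\times\R,F'^s\times\R)$.

In case (b), choose a positive continuous even function $\rho$ on $Z$ such that $F<s$ on $O=\{|y|>\rho(z)\}$. For $t\ge s$ put $U^t=O\cup(F'^t\times\R)\subset F^t$. If $X$ is $U^t$ or $F^t$, let $X^+$ and $X^-$ be the sets of points whose upward, respectively downward, vertical ray lies in $X$. These sets are open and cover $X$. They have nonempty intervals as fibers over all of $Z$, so they are contractible, and $X^+\cap X^-=F'^t\times\R$. Therefore $U^t\to F^t$ is a weak equivalence. Finally, $h_*(U^t,U^s)\cong h_{*-1}(F'^t,F'^s)$ by excision and the Thom isomorphism.
\end{proof}

\section{The new invariants}\label{sec:new}

Let $T\colon\R\to\R$ agree with $t^2/2$ on the integers and be affine between them. Its slope at $t$ is $\lfloor t\rfloor+\frac12$. The difference $\beta(t)=T(t)-t^2/2$ is even and $1$-periodic, and it equals $t(1-t)/2$ on $[0,1]$. For a link diagram $D$ and an admissible covector $\chi=Q\xi$, define a function on $N\otimes\R$ by
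\begin{equation}\label{eq:F}
\begin{split}
F_\chi(x)&=\sum_e\eta_e\,T(u_e(x))-\frac{\chi(x)}2+\frac{\chi^2-\sigma(Q)}8\\
&=\tfrac12\,Q\big(x-\tfrac\xi2,\,x-\tfrac\xi2\big)+\sum_e\eta_e\,\beta(u_e(x))-\frac{\sigma(Q)}8 .
\end{split}
\end{equation}
The second line shows that $F_\chi$ is quadratic at infinity. It also shows that $F_{-\chi}(x)=F_\chi(-x)$, and that $F_{\chi+2Qv}(x+v)=F_\chi(x)$ for $v\in N$. If $\xi\in N$, then $F_\chi$ is symmetric about the point $\xi/2$. For a knot $K$ and the vector $w$ of (G3), the value at the center is
\begin{equation}\label{eq:center}
F_{Qw}(w/2)=\frac{Q(w,w)-\sigma(Q)}8=-\frac{\sigma(K)}8 .
\end{equation}

\begin{definition}
Let $D$ be a diagram of a knot $K$, and let $\chi$ represent $\fs$. Put
\[
d_E(K,\fs)=2\,c_E(F_\chi),\qquad \delta_E(K)=2\,d_E(K,\fs_0).
\]
For $0\le i\le m$, let $\gamma_i^m(K)$ be the value $c_i^m$ of the even function $z\mapsto F_{Qw}(\frac w2+z)-F_{Qw}(\frac w2)$.
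\end{definition}

Independence of the diagram is proved in the next section.

\begin{proposition}\label{prop:basic}
The numbers $d_E$ have the following properties.
\begin{enumerate}
\item $d_E(K,\fs)\in\frac14(\chi^2-\sigma(Q))+2\Z$. In particular, $\delta_E(K)\in-\frac12\sigma(K)+4\Z$.
\item $d_E(K^!,\fs)=-d_E(K,\fs)$ for the mirror image $K^!$.
\item $d_E(K_1\#K_2,\fs_1\#\fs_2)=d_E(K_1,\fs_1)+d_E(K_2,\fs_2)$.
\item If $Q$ is positive definite, then $d_E(K,\fs)$ is the minimum of $\frac14(\chi^2-\operatorname{rank}N)$ over the covectors $\chi$ that represent $\fs$.
\end{enumerate}
\end{proposition}
\begin{proof}
The hyperplanes $x(v)-x(v')\in\Z$, taken over all pairs of vertices, triangulate $N\otimes\R$ with vertex set $N$, and $F_\chi$ is affine on each simplex. Hence $F_\chi^t$ deformation retracts to the subcomplex spanned by the lattice points it contains. At a lattice point $x$,
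\[
F_\chi(x)=\tfrac18\big((\chi-2Qx)^2-\sigma(Q)\big)\ \in\ \tfrac18\big(\chi^2-\sigma(Q)\big)+\Z .
\]
This proves (1) and (4). Passing to the mirror diagram and to $-\chi$ negates $F_\chi$, so (2) is Lemma~\ref{lem:dual}. A connected sum taken in the unbounded region joins the two Tait graphs at that vertex, so (3) is Lemma~\ref{lem:sum}(a).
\end{proof}

For alternating knots, (4) is the formula for the Ozsv\'ath--Szab\'o correction terms of $\Sigma(K)$ found in \cite{OS05}. The right-handed trefoil has a Tait graph with three parallel positive edges, and $\delta_E=1$ for every $E$.

\begin{example}\label{ex:pretzel}
Up to mirror image, the pretzel knot $P(-3,5,7)$ has a Tait graph with three vertices, for which $\sigma(Q)=0$ and
\[
F_0(x,y)=-3\,T(x)+5\,T(x-y)+7\,T(y).
\]
At lattice points this equals $(x-2y)(x-3y)$. The index is one. So $c_E(F_0)$ is the least height of a lattice path, with steps $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$, that joins the two cones on which $Q$ is negative. Such a path meets the line $y=0$. On this line the lattice values are at least $1$ except at the origin, whose neighbors have the values $1$, $2$ and $6$. Thus $c_E(F_0)\ge1$. The path $\dots,(4,2),(3,1),(2,1),(1,0),(0,0)$, followed by its negative, has height $1$. Hence $\delta_E=\pm4$.
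\end{example}

\section{Invariance}\label{sec:inv}

We shall need to compare diagrams of links as well as of knots, and they may be disconnected.

\begin{theorem}\label{thm:inv}
Let $D$ and $D'$ differ by a Reidemeister move. For every admissible covector $\chi$ of $D$ there is an admissible covector $\chi'$ of $D'$ such that $[\chi']=[\chi]$ and $c_E(\pm F_{\chi'})=c_E(\pm F_\chi)$. If $\chi=Q\xi$ with $\xi\in N(D)$, then one can take $\chi'=Q'\xi'$ with $\xi'\in N(D')$, so that the values $c_i^m$ of $\pm F_\chi$ and $\pm F_{\chi'}$, centered at $\xi/2$ and $\xi'/2$, agree as well. In particular, $d_E$, $\delta_E$ and $\gamma_i^m$ are knot invariants.
\end{theorem}

The one computation that depends on the exact shape of $T$ is the following.

\begin{lemma}\label{lem:star}
For real numbers $a,b,c$, the function
\[
G(y)=T(y-a)+T(y-b)-T(y-c)-\tfrac12(y-a-b+c)
\]
has intervals as sublevel sets, and its minimum is $T(a-b)-T(a-c)-T(b-c)$.
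\end{lemma}
\begin{proof}
Suppose first that $a,b,c$ are distinct modulo $1$. The slope
\[
G'(y)=\lfloor y-a\rfloor+\lfloor y-b\rfloor-\lfloor y-c\rfloor
\]
is an integer, and as $y$ grows it jumps by $+1,+1,-1$ periodically. Exactly one pair of consecutive upward jumps takes it from $-1$ to $+1$. Before this pair $G'\le0$, and after it $G'\ge0$. So the sublevel sets are intervals, and this property passes to limits.

The minimum is attained at both jumps of the pair. One of them is at $a+n$ for an integer $n$, and $n$ is constant on each component of the set of triples that are distinct modulo $1$. Hence $\min G$ is affine on the closure of each component, and so is the claimed value. Each closure is the convex hull of its triples with integer differences, so it is enough to compare the two at such a triple. There $G$ is affine between the points of $a+\Z$. At these points $s=y-a-b+c$ is an integer, and
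\[
G(y)=\tfrac12(s^2-s)+\tfrac12\big((a-b)^2-(a-c)^2-(b-c)^2\big).
\]
The minimum of $s^2-s$ over the integers is zero.
\end{proof}

We turn to the moves. A loop contributes nothing to $Q$ or to $F_\chi$, and neither does a pair of parallel edges of opposite signs. This deals with the first two moves when the small region is white. In the remaining cases one of the diagrams has a small black region $y$ that is absent from the other. We call that diagram $D'$ and describe the correspondence in both directions. Recall that changing $\chi'$ by an element of $2Q'N'$ only translates $F_{\chi'}$. The value of $x$ at a vertex is denoted by the name of the vertex, and $1_y$ is the indicator function of $y$.

\step{Reidemeister I}
The vertex $y$ is joined to a vertex $a$ by one edge, of sign $\varepsilon$. With $s=y-a$ we have $N'=N\oplus\Z$ and $Q'=Q\oplus\varepsilon s^2$. Modulo $2Q'N'$, the admissible covectors of $D'$ are the covectors $\chi'=\chi+\varepsilon s$ with $\chi$ admissible for $D$. Since $\varepsilon s=Q'1_y$, we have $[\chi']=[\chi]$, and $\xi$ corresponds to $\xi'=(\xi,1)$. Moreover $\chi'^2-\sigma(Q')=\chi^2-\sigma(Q)$, so
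\[
F_{\chi'}=F_\chi+\varepsilon\big(T(s)-\tfrac s2\big).
\]
The function in parentheses is convex with minimum $0$. Apply Lemma~\ref{lem:elim}(a) or (b).

\step{Reidemeister II}
The vertex $y$ is joined to $a$ by a positive edge and to $c$ by a negative one, and the regions $a$ and $c$ are merged in $D$. If $a=c$ already in $D'$, then $1_y\in\ker Q'$, admissible covectors vanish on it, and Lemma~\ref{lem:elim}(d) applies.

Otherwise one of the two regions is bounded; call it $v$. We have $Q'1_y=c-a$. The vectors $1_y$ and $1_v$ span a unimodular plane of signature $0$, and forgetting $y$ identifies its orthogonal complement with $N$. Modulo $2Q'N'$, the admissible covectors of $D'$ are those of the form $\chi'=\chi\oplus jQ'1_y$, with $\chi$ admissible for $D$ and $j\equiv Q'(1_v,1_v)\pmod2$. Such a covector does not involve $y$, and it restricts to $\chi$ on the hyperplane $a=c$. Hence $[\chi']=[\chi]$. Also $\chi'^2=\chi^2$, and $\xi$ corresponds to $\xi'=\xi\oplus j1_y$.

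The function $F_{\chi'}$ depends on $y$ only through $T(y-a)-T(y-c)$, which has slope $\lfloor y-a\rfloor-\lfloor y-c\rfloor$. It is therefore monotone in $y$ and onto $\R$ when $a\ne c$, and it equals $F_\chi$ when $a=c$. Apply Lemma~\ref{lem:elim}(c).

\step{Reidemeister III}
The triangle is not alternating, so $y$ is joined to vertices $a$ and $b$ by edges of some sign $\varepsilon$, and to a vertex $c$ by an edge of sign $-\varepsilon$. In $D$ these are replaced by edges $ab$, $ac$, $bc$ with signs $\varepsilon$, $-\varepsilon$, $-\varepsilon$. The vertices $a,b,c$ need not be distinct. With $s=y-a-b+c$ we again have $Q'=Q\oplus\varepsilon s^2$, and we take $\chi'=\chi+\varepsilon s$ as for the first move. By Lemma~\ref{lem:star},
\[
F_{\chi'}=F_\chi+\varepsilon\big(G(y)-\min G\big),
\]
and Lemma~\ref{lem:elim}(a) or (b) applies.

\medskip\noindent
Theorem~\ref{thm:inv} is now proved.\hfill$\square$

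\section{Applications}\label{sec:app}

\subsection{Definite cobordisms}
All cobordisms are smooth surfaces in $S^3\times[0,1]$. A band move has a simple effect on the functions $F_\chi$.

\begin{lemma}\label{lem:bands}
Let $L'$ be obtained from $L$ by moves along $r$ disjoint bands, and let $W$ be the branched double cover of their trace. There are connected diagrams $D$ of $L$ and $D'$ of $L'$ such that the Tait graph of $D'$ arises from that of $D$ by $r$ identifications of vertices. Moreover $X_D=X_{D'}\cup(-W)$, and the induced map on $H_2$ is the inclusion $N'\subset N$. If the band moves are oriented, then the vectors $w$ of the two diagrams coincide.
\end{lemma}
\begin{proof}
Isotope $L$ together with the bands, so that each band is short and projects into a small disk that meets the diagram in two arcs. If a band lies in a black region, pull a loop of some strand over its disk; this exchanges the colors there. Second Reidemeister moves away from the disks make both diagrams connected. Now each band crosses a white region, and the band move merges the two black regions at its ends. If the move is oriented, these regions have equal winding numbers. The white surface of $D$ is that of $D'$ with the dual bands attached, and pushing it into $B^4$ gives the decomposition of $X_D$.
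\end{proof}

In this situation, if $\chi$ and its restriction $\chi'$ to $N'$ are admissible, then \eqref{eq:F} gives
\begin{equation}\label{eq:restr}
F_\chi|_{N'\otimes\R}=F_{\chi'}+\tfrac18\big(\chi^2-\chi'^2-\sigma(Q)+\sigma(Q')\big).
\end{equation}

A \emph{ribbon concordance} from $K_0$ to a knot $K$ consists of the births of $r$ circles followed by $r$ band moves. Its double cover is a homology cobordism over $\F_2$, hence also over $\Q$.

\begin{proposition}\label{prop:ribbon}
Let $W$ be the double cover of a ribbon concordance from $K_0$ to $K$. Then $d_E(K,\ft|_{\Sigma(K)})=d_E(K_0,\ft|_{\Sigma(K_0)})$ for every spin$^c$ structure $\ft$ on $W$. Moreover $\gamma_i^m(K)=\gamma_i^m(K_0)$.
\end{proposition}
\begin{proof}
Let $L$ be the split union of $K_0$ and the $r$ circles. Take diagrams $D$ of $L$ and $D'$ of $K$ from Lemma~\ref{lem:bands}. By (G2) the kernel of $Q$ has rank $r$. It meets $N'$ trivially, because $Q'$ is nondegenerate, and $N'$ has corank at most $r$. So $N'\otimes\R$ is a complement to the kernel. Therefore $Q$ and $Q'$ have the same number of negative squares and the same number of positive squares.

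Restrict $\ft$ to the part of $W$ lying over the bands, and extend it over $X_{D'}$ by (G1). This gives a characteristic covector $\chi$ of $D$, which is admissible since $H^2(W)$ is finite. Its restriction $\chi'$ represents $\ft|_{\Sigma(K)}$, and $\chi'^2=\chi^2$. By \eqref{eq:restr}, $F_{\chi'}$ is the restriction of $F_\chi$. Lemma~\ref{lem:restr} with $j=0$ gives
\[
c_E(F_\chi)\le c_E(F_{\chi'}),\qquad c_E(-F_\chi)\le c_E(-F_{\chi'}).
\]
Reidemeister moves turn $D$ into a diagram $D_0$ of $K_0$ with $r$ small circles in its unbounded region. These circles do not affect the Tait graph. By Theorem~\ref{thm:inv} we may thus replace $\chi$ in both inequalities by a covector $\chi_0$ of $D_0$ that represents $\ft|_{\Sigma(K_0)}$. Now $F_{\chi_0}$ and $F_{\chi'}$ are both nondegenerate. By Lemma~\ref{lem:dual} the second inequality is the reverse of the first, and equality follows.

For the last claim, repeat the argument in the symmetric case with $\chi=Qw$. The center $w/2$ lies in $N'\otimes\R$. We get $c_i^m(\pm F_{\chi_0})\le c_i^m(\pm F_{\chi'})$ for all $i$, and Lemma~\ref{lem:dual} again gives equalities. The values at the centers agree by \eqref{eq:center}.
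\end{proof}

Every connected cobordism from a knot $K_0$ to a knot $K_1$ is isotopic to a composition
\begin{equation}\label{eq:normal}
K_0\longrightarrow K_0'\longrightarrow K_1'\longrightarrow K_1
\end{equation}
of a ribbon concordance, band moves between two knots, and a reversed ribbon concordance. Indeed, arrange that all births come first, then disjoint bands, then all deaths. By connectedness some of the bands join $K_0$ and the new circles in the pattern of a tree; perform these first. Read backwards, some of the remaining bands join $K_1$ and the dying circles in the pattern of a tree; perform these last.

\begin{theorem}[The inequality for definite cobordisms]\label{thm:definite}
Let $W$ be the branched double cover of a connected cobordism, orientable or not, from a knot $K_0$ to a knot $K_1$. If $W$ is negative definite, then for every spin$^c$ structure $\ft$ on $W$
\[
d_E(K_1,\ft|_{\Sigma(K_1)})-d_E(K_0,\ft|_{\Sigma(K_0)})\ \ge\ \frac{c_1(\ft)^2+b_2(W)}4 .
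\]
\end{theorem}
\begin{proof}
The outer pieces of \eqref{eq:normal} affect neither side, by Proposition~\ref{prop:ribbon}. So we may assume that the cobordism consists of band moves. Take diagrams $D$ of $K_0$ and $D'$ of $K_1$ from Lemma~\ref{lem:bands}. Since $X_D=X_{D'}\cup(-W)$, the orthogonal complement of $N'$ in $N$ is positive definite of rank $b_2(W)$. Hence $Q$ and $Q'$ have the same number of negative squares, and $\sigma(Q)-\sigma(Q')=b_2(W)$.

Extend $\ft$ over $X_{D'}$, and let $\chi$ be the resulting covector. Then $\chi$ and $\chi'$ represent the two restrictions of $\ft$, and $\chi^2-\chi'^2=-c_1(\ft)^2$. Lemma~\ref{lem:restr} and \eqref{eq:restr} give
\[
c_E(F_\chi)\le c_E(F_{\chi'})-\tfrac18\big(c_1(\ft)^2+b_2(W)\big).\qedhere
\]
\end{proof}

\begin{corollary}
Each $\delta_E$ is a surjective homomorphism from the smooth concordance group to $\Z$. If $K$ bounds a slice disk, then $d_E(K,\fs)=0$ for every $\fs$ that extends over the double cover of $B^4$ branched along the disk.
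\end{corollary}
\begin{proof}
The double cover of a concordance is spin and has $b_2=0$. Apply Theorem~\ref{thm:definite} in both directions, and use Proposition~\ref{prop:basic} and the value on the trefoil.
\end{proof}

For instance, Example~\ref{ex:pretzel} shows that $P(-3,5,7)$ is not smoothly slice. This knot has Alexander polynomial $1$, so it is topologically slice by Freedman's theorem \cite{FQ}. For an earlier proof through gauge theory see \cite{Rud}.

\begin{corollary}[Donaldson's theorem for branched double covers]
Let $X$ be the double cover of $S^4$ branched along a closed connected smooth surface. If the intersection form of $X$ is definite, then it is diagonal. In particular, a definite Goeritz lattice of a slice knot embeds in the diagonal lattice of the same rank.
\end{corollary}
\begin{proof}
Orient $S^4$ so that $X$ is negative definite. Removing two small balls centered on the surface leaves a cobordism between unknots. By Theorem~\ref{thm:definite}, every characteristic vector $\chi$ of the form satisfies $|\chi^2|\ge b_2(X)$. Elkies \cite{El} proved that a definite unimodular lattice with this property is diagonal. For the last claim, take the union of the pushed-in white surface and a slice disk.
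\end{proof}

\subsection{The slice genus}
The symmetric invariants give information even when the double cover is indefinite.

\begin{theorem}\label{thm:genus}
Suppose there is a connected oriented cobordism of genus $g$ from $K_0$ to $K_1$. Put $j=g+\frac12(\sigma(K_1)-\sigma(K_0))$. Then $j\ge0$, and
\[
\gamma_i^m(K_0)\le\gamma^m_{i+j}(K_1)\qquad\text{whenever } i+j\le m .
\]
In particular, if $\gamma_i^m(K)<0$, then the slice genus satisfies $g_4(K)>i-\frac12\sigma(K)$.
\end{theorem}
\begin{proof}
By \eqref{eq:normal} and Proposition~\ref{prop:ribbon} we may assume that the cobordism consists of $2g$ oriented band moves. Take diagrams from Lemma~\ref{lem:bands}; then $N'$ has corank $2g$ in $N$. The two diagrams share the vector $w$, so (G3) gives $\sigma(Q)-\sigma(Q')=\sigma(K_0)-\sigma(K_1)$. Hence $Q$ has $j$ more negative squares than $Q'$, and $j\ge0$. By \eqref{eq:restr}, the even function that defines the $\gamma$'s of $K_0$ restricts to that of $K_1$. Apply Lemma~\ref{lem:restr}. For the last claim take $K_0$ to be the unknot, whose invariants vanish.
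\end{proof}

The next statement contains the Milnor conjecture. It is known from \cite{KM,Rud,Ras}. Here it reduces to the computation behind the Borsuk--Ulam theorem.

\begin{corollary}
If $D$ is a positive diagram of a knot $K$, then $g_4(K)$ equals the genus $g(D)$ of the surface given by Seifert's algorithm.
\end{corollary}
\begin{proof}
In a positive diagram $\eta_e=+1$ on $\mathcal E_0$ and $\eta_e=-1$ on $\mathcal E_1$. The function $T$ is affine near $\pm\frac12$ and equals $|t|/2$ near $0$. Linear terms cancel by symmetry, so for small $z$
\[
F_{Qw}(\tfrac w2+z)-F_{Qw}(\tfrac w2)=-\tfrac12\sum_{e\in\mathcal E_1}|u_e(z)| .
\]
Let $v$ be the number of vertices, and let $b$ be the number of components of the spanning subgraph $\Gamma$ with edge set $\mathcal E_1$. The forms $u_e$ with $e\in\mathcal E_1$ span a space of dimension $a=v-b$. So the displayed function is negative on a small symmetric sphere $S^{a-1}$.

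The Seifert circles bound a regular neighborhood of $\Gamma$, so there are $2b-v+|\mathcal E_1|$ of them. Thus $2g(D)=|\mathcal E_0|+v-2b+1$. By (G3) the index satisfies $2k=v-1-\sigma(K)-|\mathcal E_0|$. Together these give
\[
a-k=g(D)+\tfrac12\sigma(K).
\]
If $a\le k$, then $g_4(K)\ge-\frac12\sigma(K)\ge g(D)$ by Theorem~\ref{thm:genus}. Otherwise take $m=a-1$. The diagonal in $S^{a-1}\times S^m$ defines a cycle $\RP^m$ in a negative sublevel set. Under the Thom isomorphism its image is the cap product of $[\RP^m]$ with the Euler class of $k$ tautological line bundles, which is $e_{m-k}$. Hence $\gamma^m_{a-k-1}(K)<0$, and Theorem~\ref{thm:genus} gives $g_4(K)\ge g(D)$.
\end{proof}

\subsection{Linear independence}
On knots with a definite Goeritz form, $\delta_E$ does not depend on $E$. In general there is no linear relation between these homomorphisms.

\begin{theorem}\label{thm:indep}
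The homomorphisms $\delta_E$ are linearly independent, where $E$ runs over $H\Q$, all $H\F_p$, and all Morava $K$-theories $K(n)$ at all primes. In particular, at most one of them is the Manolescu--Owens invariant.
\end{theorem}

Suppose that a finite sum $\sum_Ea_E\delta_E$ vanishes on all knots. The trefoil shows that $\sum a_E=0$. Call a nondegenerate function $F$ \emph{null} if $\sum a_Ec_E(F)=0$. Adding a constant to $F$ does not affect this property. We show that larger and larger classes of functions are null, and then deduce that all $a_E$ vanish.

\step{Plane networks}
Let $\Gamma$ be a connected plane graph with a root vertex and with two rational weights $\lambda_e,\kappa_e$ on each edge. On the real functions $z$ on its vertices that vanish at the root, consider
\begin{equation}\label{eq:network}
F(z)=\sum_e\Big(\tfrac12\lambda_e\,u_e(z)^2+\kappa_e\,T(u_e(z))\Big).
\end{equation}
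We claim that $F$ is null whenever it is nondegenerate.

Fix a spanning tree of $\Gamma$ and a positive integer $\nu$ such that all $\nu\lambda_e$ and $\nu\kappa_e$ are even integers. For an odd number $M$, replace each edge $e$ by the following paths, drawn in parallel:
\begin{itemize}
\item $\nu M|\lambda_e|$ single edges with the sign of $\lambda_e$;
\item $\nu M^2|\kappa_e|$ paths, each made of $M$ edges with the sign of $\kappa_e$;
\item if $e$ is in the tree, one path made of two positive edges.
\end{itemize}
The result is the Tait graph of a link $K_M$, with the root as the unbounded region.

This link is a knot. Indeed, let $x$ lie in the kernel of $Q$ modulo $2$. Then $u_e(x)$ is constant modulo $2$ along each path, and on a path of odd length it equals the difference of the values of $x$ at the ends. Paths of odd length come in even bundles, so their contributions at the ends cancel. Hence the $u_e(x)$ form a cycle modulo $2$ on the subdivided tree, where they must vanish. It follows that $x\equiv0$, so the determinant is odd.

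Let $\xi$ be the indicator function of the midpoints of the tree paths. The other edges form a subgraph with all degrees even, so $\chi=Q\xi$ is characteristic, and it represents $\fs_0$. The function $F_\chi$ is convex or concave in the inner vertices of each path. We eliminate them one at a time by Lemma~\ref{lem:elim}(a) and (b). Let $u$ be the difference of the values at the ends of a path. By convexity of $T$, a path of length $M$ then contributes $\pm M\,T(u/M)$. A tree path, with its share of $-\chi/2$, contributes $\frac14(u^2-1)+2\beta(\frac{u+1}2)$.

Now drop the constant term of \eqref{eq:F}, substitute $x=Mz$, and divide by $\nu M^3$. We obtain $F$, plus a quadratic form with coefficients $O(M^{-1})$, plus a Lipschitz function bounded by $O(M^{-2})$. By Lemma~\ref{lem:sum}(b),
\[
\delta_E(K_M)=C_M+4\nu M^3\big(c_E(F)+o(1)\big)\qquad\text{as }M\to\infty,
\]
where $C_M$ does not depend on $E$. Therefore $F$ is null.

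\step{Removing planarity}
Next let $F(z)=q(z)+\sum_i\kappa_i\beta(z_i)$ on $\R^r$, where $q$ is a nondegenerate rational quadratic form and the $\kappa_i$ are rational. It has the form \eqref{eq:network} for the complete graph on vertices $0,1,\dots,r$ with root $0$, and $\kappa_e\ne0$ only on edges at the root. Put $1,\dots,r$ on a line, the root below it, and the edges that avoid the root above it. Then only edges with $\kappa_e=0$ cross each other. We erase those of them that have $\lambda_e=0$.

We remove the crossings with the star--mesh identity. For $S=\sum s_i\ne0$ it reads
\[
\sum_is_i(y-z_i)^2=S\Big(y-\sum_i\frac{s_iz_i}S\Big)^2+\sum_{i<j}\frac{s_is_j}S(z_i-z_j)^2 .
\]
With two terms it allows us to subdivide edges. So we may assume that each crossing is between the diagonals $13$ and $24$ of a small square, with nonzero weights $\lambda$ and $\lambda'$. Choose $t\in\{1,2\}$ with $t\lambda+\lambda'\neq0$, and put
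\[
(s_1,s_2,s_3,s_4)=\big(t\lambda,\ \lambda',\ -(t\lambda+\lambda'),\ -t(t\lambda+\lambda')\big).
\]
Then $S=s_4\ne0$, $s_1s_3/S=\lambda$ and $s_2s_4/S=\lambda'$. Replace the diagonals by a star with weights $s_i$, together with the four sides of the square with weights $-s_is_j/S$. Each of these operations adds to $F$ a nonzero multiple of the square of a new coordinate. By Lemma~\ref{lem:sum}(a) this preserves $c_E$. We arrive at a plane network, so $F$ is null.

\step{Arbitrary even functions}
Let $q$ and $\kappa_i$ be as before, and let $\ell_i$ be rational linear forms on $\R^r$. The function
\[
q(z)+\sum_iy_i\big(x_i-\ell_i(z)\big)+\sum_i\kappa_i\,\beta(x_i)
\]
is null by the previous step. Eliminating the $y_i$ by Lemma~\ref{lem:elim}(c) shows that $q+\sum\kappa_i\beta(\ell_i)$ is null. M\"obius inversion of the Fourier series $\beta(t)=\frac1{12}-\frac1{2\pi^2}\sum_{j\ge1}j^{-2}\cos2\pi jt$ gives the uniformly convergent expansion
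\[
\cos2\pi t=-2\pi^2\sum_{j\ge1}\frac{\mu(j)}{j^2}\Big(\beta(jt)-\frac1{12}\Big).
\]
By uniform approximation, $q+g$ is null for every even Lipschitz function $g$ that is periodic under $l\Z^r$ for some integer $l\ge1$. An even Lipschitz function $g$ with compact support is the limit of its periodizations in the sense of Lemma~\ref{lem:sum}(b). So $q+g$ is null for these $g$ as well.

\step{Test functions}
Let $V$ be a finite spectrum with dual $DV$. For large $k$, the unit of the ring spectrum $V\wedge DV$ is represented by the inclusion of a sphere $S^{k-1}$ into a finite complex $Y$. The sphere vanishes in $\widetilde E_*(Y)$ if and only if $E_*(V\wedge DV)=0$, that is, if and only if $E_*(V)=0$.

Choose a map $f$ from $Y$ to the unit ball of $\R^k$ that extends the identity of $S^{k-1}$, an embedding $\iota\colon Y\to\R^l$, and a function $\rho\colon Y\to[0,1]$ with zero set $S^{k-1}$. Then $(f,\rho\iota,\rho)$ embeds $Y$ in $\R^k\times\R^{l+1}$, whose coordinates we call $(z_-,z_+)$. Put $q_1=1+|z_+|^2-|z_-|^2$. Any two of the sets $Y$, $-Y$ and $\{q_1\le0\}$ intersect exactly in $S^{k-1}$, and the last one deformation retracts to this sphere. Define
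\[
F(z)=q_1(z)\cdot\min\big(1,\operatorname{dist}(z,Y\cup-Y)\big).
\]
This function is even and differs from $q_1$ by a Lipschitz function with compact support, so it is null. We have $F\ge0$ on $\{z_-=0\}$, whence $c_E(F)\ge0$.

The set $P=\{F\le0\}$ is the union of the three sets above. By the Mayer--Vietoris sequence, the sphere vanishes in $\widetilde E_*(P)$ if and only if it vanishes in $\widetilde E_*(Y)$. If it does, then $c_E(F)=0$. Conversely, suppose that $c_E(F)=0$. By \eqref{eq:push}, the sphere then vanishes in $F^\varepsilon\cap\{|z_+|\le R\}$ for every $\varepsilon>0$. The part of this set outside $P$ is bounded. Being a closed absolute neighborhood retract, $P$ is a retract of some neighborhood, and this neighborhood contains the set for small $\varepsilon$. So the sphere vanishes in $P$. We have shown that
\[
c_E(F)=0\ \text{ if }E_*(V)=0,\qquad c_E(F)>0\ \text{ if }E_*(V)\ne0 .
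\]

\step{Conclusion}
Fix a prime $p$. For every $n\ge1$, Mitchell \cite{Mit} constructed a finite spectrum $V$ whose integral homology is a nonzero finite $p$-group, with $K(j)_*(V)=0$ for $j<n$ and $K(n)_*(V)\ne0$. It is acyclic for $H\Q$ and for all our theories at other primes, but not for $H\F_p$. First take $n$ larger than all heights that occur in the relation. The corresponding test function is null, which gives $a_{H\F_p}=0$. Next suppose that $a_{K(n)}\ne0$ for some $n$ at the prime $p$, and take the largest such $n$. The test function gives $a_{K(n)}c_{K(n)}(F)=0$, a contradiction. Only $a_{H\Q}$ is left, and it vanishes because $\sum a_E=0$.

\medskip\noindent
Theorem~\ref{thm:indep} is now proved.\hfill$\square$

\end{document}
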